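# The conformal spectrum of the six-vertex model and the Pinson–Arguin formulas on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $-1<\Delta\le0$ we determine the entire low-lying spectrum of the six-vertex transfer matrix, with multiplicities and with no hypothesis on Bethe roots. We deduce the Coulomb gas formula for the torus partition function and the low-energy spectrum of the XXZ chain. We also prove the wrapping probabilities predicted by Pinson for critical bond percolation on $\mathbb Z^2$, and by Arguin for the random-cluster model, for all $0<q<4$.

## 1. Results

Fix $\gamma\in(0,\pi/2]$. Consider the six-vertex model with weights $a=b=\sin(\gamma/2)$ and $c=\sin\gamma$, so that $\Delta=-\cos\gamma$. Put $g=1-\gamma/\pi$, $\beta=\pi/\gamma$, and
$$s(x)=\frac{\beta}{2\pi\cosh\beta x},\qquad \log\kappa(\lambda)=\int_{\mathbb R}\log\big(\sinh^2(\lambda-x)+\sin^2\gamma\big)s(x)\,dx\quad(|\operatorname{Im}\lambda|<\gamma).$$

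Let $\mathbb T$ be the quotient of $\mathbb Z^2\subset\mathbb C$ by the periods $\omega_1=N$ and $\omega_2=S+iM$, with $N$ and $S+M$ even. We let $N\to\infty$ with $\omega_2/\omega_1\to\tau=\tau_1+i\tau_2$, where $\tau_2>0$.

The arrows of a configuration sum to $2(j\omega_1+k\omega_2)$, and $(j,k)\in\mathbb Z^2$ is its *winding*. Let $Z_{j,k}$ be the total weight of the configurations with this winding, and put
$$G_{j,k}=\exp\big(-\pi g|j+k\tau|^2/\tau_2\big).$$

**Theorem A (torus partition function).** With $\eta$ the Dedekind function,
$$\kappa(0)^{-NM}Z_{j,k}\longrightarrow\sqrt{g/\tau_2}\;|\eta(\tau)|^{-2}\,G_{j,k}\qquad\text{in }\ell^1(\mathbb Z^2).$$
In particular, the winding converges in law to a discrete Gaussian.

The black faces of a chessboard colouring of $\mathbb T$ form a square-lattice torus. On it, take the random-cluster model with $q=4\cos^2\gamma\in(0,4)$ and $p=\sqrt q/(1+\sqrt q)$. Let $\Gamma\subset\mathbb Z^2$ be the group generated by the homology classes of the open cycles. It is $0$, $\mathbb Z^2$, or $\mathbb Z(j,k)$ with $j,k$ coprime.

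**Theorem B (Pinson–Arguin formulas).** The law of $\Gamma$ converges to the law proportional to
$$W_0=\tfrac12\sum_{j,k}(-1)^{\gcd(j,k)}G_{j,k},\qquad W_{\mathbb Z^2}=qW_0,\qquad W_{\mathbb Z(j,k)}=\sum_{d\in\mathbb Z}\big(\cos2\gamma d-(-1)^d\big)G_{dj,dk}.$$

For example, take $q=1$ and $(N,S,M)=(2L,L,L)$. Critical bond percolation on $(\mathbb Z/L\mathbb Z)^2$ then has a non-contractible open cycle with probability tending to $0.690473\ldots$.

Both theorems follow from a spectral result. Give an edge the value $+1$ if its arrow points up or right, and $-1$ otherwise. Let $V$ be the row transfer matrix of width $N$ with twist $\theta=\pi\varepsilon$: one fixed horizontal edge, of value $\alpha$, carries the extra weight $e^{i\theta\alpha}$. Let $U$ be the translation one step to the right, with the same weight for the value crossing that edge.

Both operators preserve the space $\mathcal H_k$ on which the vertical values sum to $2k$. For a joint eigenvector with eigenvalues $v\ne0$ and $u$, define $h,\bar h$ by
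$$|v|=\kappa(0)^Ne^{-2\pi(h+\bar h-1/12)/N},\qquad u\operatorname{sgn}v=e^{-2\pi i(h-\bar h)/N},\qquad -\tfrac N2<h-\bar h\le\tfrac N2 .$$
Its *energy* is $\mathcal E=h+\bar h-1/12$. If $v=0$, put $\mathcal E=\infty$.

**Theorem C (complete low-lying spectrum).** For real $\varepsilon$, the multiset of triples $(k,h,\bar h)$ converges to the multiset
$$\Big(k,\ \frac{(\varepsilon+m-gk)^2}{4g}+|\mu|,\ \frac{(\varepsilon+m+gk)^2}{4g}+|\bar\mu|\Big),$$
indexed by $k,m\in\mathbb Z$ and integer partitions $\mu,\bar\mu$. That is, if $E$ is not a limiting energy, then for large $N$ the triples with $\mathcal E<E$ are in bijection with the limiting ones, and converge to them.

**Theorem D (XXZ chain).** Let $\mathbf H=\sum_{i\in\mathbb Z/N\mathbb Z}(\sigma^x_i\sigma^x_{i+1}+\sigma^y_i\sigma^y_{i+1}+\cos\gamma\,\sigma^z_i\sigma^z_{i+1})$, with $N$ even. For a constant $e_\infty$, the spectrum of $\frac{\gamma N}{4\pi^2\sin\gamma}(\mathbf H-Ne_\infty)$ converges in the same sense to the energies of Theorem C at $\varepsilon=0$. In particular, the spectral gap is asymptotic to $2\pi(\pi-\gamma)\sin\gamma/(\gamma N)$.

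### Previous work

The formulas were predicted by Di Francesco, Saleur and Zuber [4], Pinson [5], Arguin [6], and in the Bethe ansatz literature [7–9]. The best rigorous results I know are the following.

- **Free fermions.** Boutillier and de Tilière [1] proved the discrete Gaussian law for honeycomb dimers. Dubédat [2] and Kenyon, Sun and Wilson [3] extended it to other dimer models. For the six-vertex model, dimers reach only $\Delta=0$. For $q=2$, the Ising partition functions give information on $\Gamma$ modulo 2.
- **Individual eigenvalues.** Kozlowski [10] obtained finite-size expansions for the ground state and for a class of real solutions of the Bethe equations; see also [11]. These results do not enumerate the low-lying eigenvalues.
- **Scaling limits.** For $-1\le\Delta\le-1/2$, the height function converges to the Gaussian free field in the plane [12] and in simply connected domains [13]. The latter paper also covers $\Delta$ near $0$. It leaves the torus open, noting that it requires eigenvalue estimates. Conformal invariance for $q=4$ is proved in [14]. For $q\in[1,2)\cup(2,4)$, the scaling limit on $\mathbb Z^2$ remains conjectural [15].

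To my knowledge, Theorems A–D are new for every $\gamma<\pi/2$. I do not treat $\Delta=-1$ or $\Delta>0$, and I do not prove convergence of interfaces.

### Method

The key idea of [1] is to twist the weights, find the constant-order term of the twisted partition function as a theta series, and read off the winding law. There, a product formula for determinants supplies that term. We replace the product formula by three steps.

1. A Schwarz lemma constrains *every* eigenvalue (§3).
2. This forces every low-lying energy close to one of a discrete family of explicit functions of $(\gamma,\theta)$ (§§4–5).
3. Analyticity in the twist carries the multiplicities over from the free-fermion point (§6).

I borrow the inversion relation from Baxter [16], the counting function and the idea of the dilogarithm trick from [8, 9], continuation in $\Delta$ from Yang and Yang [19], and the exchange of the two torus directions from Cardy [20].

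Throughout, $\gamma\in[\gamma_0,\pi/2]$ for a fixed $\gamma_0>0$, and $E\ge1$. Constants $C,c>0$ depend only on $\gamma_0$. The symbols $O$ and $o$ may also depend on $E$. The twist is real unless stated otherwise.

## 2. Algebraic input

Let $\mathbf T(\lambda)$ be the twisted transfer matrix with weights $a=\sin(\gamma/2-i\lambda)$, $b=\sin(\gamma/2+i\lambda)$ and $c=\sin\gamma$. Here $a$ is the weight when all four edge values agree. Put $\varphi(\lambda)=\sinh^N\lambda$.

**Commutation [16].** The $\mathbf T(\lambda)$ commute, and $\mathbf T(\lambda)^*=\mathbf T(\bar\lambda)$. We have $V=\mathbf T(0)$ and $U=\mathbf T(i\gamma/2)/\sin^N\gamma$, with $U^N=e^{2ik\theta}$ on $\mathcal H_k$. Hence
$$h-\bar h+k\varepsilon\in\mathbb Z.\tag{1}$$
A joint eigenvalue $T(\lambda)$ is real on $\mathbb R$, and $e^{N\lambda}T(\lambda)$ is a nonzero polynomial of degree at most $N$ in $e^{2\lambda}$. Arrow reversal sends $(k,\theta)$ to $(-k,-\theta)$, so in §§2–5 we assume $k\ge0$.

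**Fusion [17].** One has
$$\mathbf T(\lambda+\tfrac{i\gamma}2)\mathbf T(\lambda-\tfrac{i\gamma}2)=\varphi(\lambda+i\gamma)\varphi(\lambda-i\gamma)+\varphi(\lambda)\mathbf T_2(\lambda),\tag{2}$$
where $\mathbf T_2=\operatorname{tr}_{\mathbb C^3}\big(\operatorname{diag}(e^{2i\theta},1,e^{-2i\theta})L_1\cdots L_N\big)$, up to unitary conjugation. The operator $L$ on $\mathbb C^3\otimes\mathbb C^2$ is the orthogonal sum of two scalars $\sinh(\lambda+i\gamma)$ and two blocks
$$\begin{pmatrix}\sinh\lambda&i\sqrt{\sin\gamma\sin2\gamma}\\ i\sqrt{\sin\gamma\sin2\gamma}&\sinh(\lambda-i\gamma)\end{pmatrix}.$$

**Baxter's equation.** Call $(\gamma,\theta)$ *generic* if $\gamma/\pi\notin\mathbb Q$ and $\theta\notin\gamma\mathbb Z+\pi\mathbb Z$. For generic parameters, every eigenvalue on $\mathcal H_k$ satisfies
$$(-1)^kT(\lambda)Q(\lambda)=e^{i\theta}\varphi(\lambda+\tfrac{i\gamma}2)Q(\lambda-i\gamma)+e^{-i\theta}\varphi(\lambda-\tfrac{i\gamma}2)Q(\lambda+i\gamma),\tag{3}$$
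where $Q=\text{const}\cdot\prod_{l=1}^n\sinh(\lambda-\lambda_l)$ is real on $\mathbb R$ and $n=N/2-k$. We take $\operatorname{Im}\lambda_l\in(-\pi/2,\pi/2]$.

To justify this, we use the theorem of Tarasov and Varchenko [18, §4]: for the inhomogeneous chain with parameters in general position, Bethe vectors form a basis. In that case (3) is a linear system with a nonzero solution $Q=\sum_{l=0}^nc_le^{(n-2l)\lambda}$. Its maximal minors, evaluated on the commuting coefficients of $\mathbf T$, therefore vanish. By continuity they vanish for all parameters, so a nonzero solution always exists.

If $c_l$ is its first nonzero coefficient, letting $\lambda\to+\infty$ gives $\sin(l\gamma)\sin(\theta+(k+l)\gamma)=0$. For generic parameters this forces $l=0$. Likewise $c_n\neq0$. So $Q$ has full degree and is unique up to a scalar, and it can be chosen real.

## 3. A bound for all eigenvalues

Since $\hat s(\omega)=1/(2\cosh(\gamma\omega/2))$, we have
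$$\kappa(\lambda+\tfrac{i\gamma}2)\kappa(\lambda-\tfrac{i\gamma}2)=\sinh(\lambda+i\gamma)\sinh(\lambda-i\gamma),\qquad\kappa(\tfrac{i\gamma}2)=\sin\gamma .$$
Put $F=T/\kappa^N$ and $Y(\lambda)=\varphi(\lambda)T_2(\lambda)/(\varphi(\lambda+i\gamma)\varphi(\lambda-i\gamma))$. Both are bounded and holomorphic on the strip $|\operatorname{Im}\lambda|\le\gamma/2$. By (2), inside the strip,
$$F(\lambda+\tfrac{i\gamma}2)F(\lambda-\tfrac{i\gamma}2)=1+Y(\lambda).\tag{4}$$

**Lemma 1.** For every eigenvalue, $|Y(\lambda)|\le3|\tanh(\beta\lambda/2)|^N$ on the strip.

*Proof.* At $\lambda=x+i\gamma/2$, the diagonal entries of each block of $L$ are complex conjugates, and
$$|\sinh(x+\tfrac{i\gamma}2)|^2+\sin\gamma\sin2\gamma=|\sinh(x+\tfrac{3i\gamma}2)|^2 .$$
So $L$ is $|\sinh(x+3i\gamma/2)|$ times a unitary operator, and $\|\mathbf T_2\|\le3|\varphi(x+3i\gamma/2)|$. Thus $|Y|\le3$ on the upper boundary line, and by conjugation on the lower one. As $Y$ vanishes to order $N$ at $0$, the maximum principle applies to $Y/\tanh^N(\beta\lambda/2)$. ∎

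By (4), $|F(x\pm i\gamma/2)|^2=1+Y(x)$, so $|F|\le2$ on the strip. Let $\rho$ run over the zeros of $F$ in the open strip. There are at most $N$ of them, and they are symmetric under conjugation. Since $\log|F|$ grows at most linearly in absolute value at infinity, the Poisson–Jensen formula gives
$$F(\lambda)=\pm\prod_\rho\tanh\frac{\beta(\lambda-\rho)}2\ \exp\int s(\lambda-x)\log(1+Y(x))\,dx.\tag{5}$$

Put $w(\rho)=\cos(\beta\operatorname{Im}\rho)/\cosh(\beta\operatorname{Re}\rho)$, so that $-\log|\tanh(\beta\rho/2)|=\operatorname{artanh}w(\rho)$. Then
$$\frac{2\pi\mathcal E}N=\sum_\rho\operatorname{artanh}w(\rho)-\int s\log(1+Y).$$
Substituting $y=\tanh(\beta x/2)$ in Lemma 1 gives $\int s|Y|\le C/N$. Hence **every eigenvalue has $\mathcal E\ge-C$**. Moreover, $\mathcal E\le E$ implies
$$\sum_\rho w(\rho)+\int s\,|\log(1+Y)|\le CE/N.\tag{6}$$

**Lemma 2.** Let $\mathcal E\le E$. There are real $A,B=O(1)$ such that
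$$F(\lambda)=\pm\exp\Big(-\frac{2\pi}N\big(Ae^{\beta\lambda}+Be^{-\beta\lambda}\big)+O(N^{-3/2})\Big)$$
for $|\operatorname{Re}\lambda|\le3\log\log N$ and $-\gamma/8\le\operatorname{Im}\lambda\le5\gamma/8$. Consequently $h=A+\frac1{24}+o(1)$ and $\bar h=B+\frac1{24}+o(1)$.

*Proof.* For a zero $\rho$, we have $Y=-1$ at whichever of $\rho\pm i\gamma/2$ lies in the strip. Lemma 1 gives
$$N|\sin(\beta\operatorname{Im}\rho)|\le(\log3)\cosh(\beta\operatorname{Re}\rho).$$
Together with (6), this gives $\cosh(\beta\operatorname{Re}\rho)\ge cN/E$.

For $\operatorname{Re}\rho>0$, the factor in (5) is $-\exp\big(-2e^{\beta(\lambda-\rho)}+O(|e^{\beta(\lambda-\rho)}|^3)\big)$. The errors sum to $O(N^{-3/2})$. The sum of the $e^{-\beta\rho}$ is real, and it is $O(1/N)$ by (6). Zeros with $\operatorname{Re}\rho<0$ are treated symmetrically.

Split the integral in (5) at $e^{\beta|x|}=N^{3/4}$. On the outer parts, $s(\lambda-x)=\frac\beta\pi e^{\pm\beta(\lambda-x)}(1+O(N^{-1}))$, and (6) applies. Deform the middle part to the other three sides of a rectangle of height $\gamma/4$. This continues (5) analytically to the stated region. On the rectangle $|Y|\le3e^{-cN^{1/4}}$, so this part is negligible.

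Evaluating at $0$ and at $i\gamma/2$ gives the last assertion. ∎

## 4. Real zeros and Bethe roots

**Lemma 3.** If $\mathcal E\le E$, the number $H$ of real zeros of $T$ is at most $C\sqrt E$.

*Proof.* Put $r=\sqrt E$. We may assume $r<N$. Define $X>0$ by $Ne^{-\beta X}=r$.

For $X'\in\{X,X+4\}$, let $\mathcal N(X')$ consist of the zeros with $|\operatorname{Re}\rho|\le X'+1$ and $|\operatorname{Im}\rho|\le\gamma/4$. By (6), there are at most $CEe^{\beta X}/N=Cr$ of them.

For any other zero and any real $|x|\le X'$, the number $w(\rho-x)$ is bounded away from $1$ and is at most $e^{\beta X'}w(\rho)$. Also $s(x-y)\le e^{\beta X'}s(y)$. So (5) and (6) give
$$\log|F(x)|\ge\sum_{\rho\in\mathcal N(X')}\log\Big|\tanh\frac{\beta(x-\rho)}2\Big|-Cr\qquad(|x|\le X').\tag{7}$$

On the cylinder $\mathbb C/i\pi\mathbb Z$, define
$$f(\lambda)=\log|T(\lambda)|-N\int\log\big|\sinh^2(\lambda-x)+\sin^2\gamma\big|\,s(x)\,dx .$$
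This function is bounded above, and it equals $\log|F|$ for $|\operatorname{Im}\lambda|<\gamma$. It is subharmonic apart from a negative Riesz mass $Ns(x)\,dx$ on each line $\operatorname{Im}\lambda=\pm\gamma$. By (4), continuity and Lemma 1,
$$f(x\pm i\gamma)\le\log4-\log|F(x)|.\tag{8}$$

Let $\psi(\lambda)=\log\big|\tanh\frac{\lambda-i\gamma}4\tanh\frac{\lambda-i\pi+i\gamma}4\big|$. On the complementary strip $\gamma/2\le\operatorname{Im}\lambda\le\pi-\gamma/2$, consider
$$\tilde f(\lambda)=f(\lambda)+\sum_{\rho\in\mathcal N(X)}\psi(\lambda-\rho)+N\int_{|x|>X}\psi(\lambda-x)s(x)\,dx .$$
The added terms are nonpositive. The last one cancels the negative mass over $|x|>X$. So $\tilde f$ is subharmonic off the two slits $[-X,X]+i\gamma$ and $[-X,X]+i(\pi-\gamma)$.

On the boundary lines, $\tilde f\le\log2$. On the slits, $\tilde f\le Cr$ by (7) and (8), because $|\tanh(\zeta/4)|\le C|\tanh(\beta\zeta/2)|$ for $|\operatorname{Im}\zeta|\le\gamma/4$. The maximum principle gives $\tilde f\le Cr$.

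For $\operatorname{Re}\lambda\ge X+2$, the added terms are at least $-Cr$. Hence $f\le Cr$ on this whole half-cylinder.

Averaging (7) with $X'=X+4$ yields a point $x_*\in[X+3,X+4]$ with $f(x_*)\ge-Cr$. Map the half-cylinder to the unit disc by $e^{-2(\lambda-X-2)}$, and apply the Poisson–Jensen formula at the image of $x_*$. The negative mass is at most $Cr$, and it lies at distance at least $c$ from this point. Each real zero beyond $X+4$ contributes a Green function of at least $c$. So there are at most $Cr$ such zeros.

The left side is symmetric, and the remaining real zeros lie in $\mathcal N(X+4)$. ∎

For $0<|y|<\pi$, put
$$K_y(x)=-\frac1\pi\frac d{dx}\arg\sinh(x+iy)=\frac{\sin2y}{\pi(\cosh2x-\cos2y)}.$$
Put also $K_0=0$ and $K=K_\gamma$. Then $\|K_y\|_1\le1$ and $\int K_y=\operatorname{sgn}y-2y/\pi$. In particular, $\|K\|_1=1-2\gamma/\pi<1$.

For $0<y<\pi$, we have $\hat K_y(\omega)=\sinh((\frac\pi2-y)\omega)/\sinh(\frac\pi2\omega)$. So, for $\gamma<\pi/2$,
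$$s+K*s=K_{\gamma/2},\qquad K_{\gamma+\pi/2}*s=K_{\gamma/2+\pi/2}.\tag{9}$$

For generic parameters, let $\nu$ be the counting measure of the roots $\lambda_l$, and let $\nu_r$ be its restriction to $\mathbb R$. Put $\nu_0=Ns(x)\,dx$ and $D(x)=(\nu_r-\nu_0)((-\infty,x])$.

**Lemma 4.** For generic parameters and $\mathcal E\le E$, the quantities $k$, $\|D\|_\infty$ and the number $n_c$ of non-real roots are all at most $C\sqrt E$.

*Proof.* On $\mathbb R$, write
$$e^{i\theta}\varphi(x+\tfrac{i\gamma}2)Q(x-i\gamma)=P(x)e^{-i\pi z(x)},$$
with $P$ and $z$ real and analytic. The zeros of $P$ come from roots with $\operatorname{Im}\lambda_l=-\gamma$. Equation (3) becomes
$$(-1)^kTQ=2P\cos\pi z,\qquad z'(x)=NK_{\gamma/2}(x)-\sum_lK_{\gamma+\operatorname{Im}\lambda_l}(x-\operatorname{Re}\lambda_l).\tag{10}$$
Conjugation symmetry gives $\sum\operatorname{Im}\lambda_l\ge0$. Hence
$$\int_{\mathbb R}z'\ge Ng-n(1-2\gamma/\pi)=n+2gk.$$

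Each point where $z\in\mathbb Z+\frac12$ is a zero of $TQ$. So $\nu_r(I)\ge\int_Iz'-H-1$ for every interval $I$. Taking $I=\mathbb R$ gives $n_c+2gk\le H+1$.

Applying the same inequality to a half-line and its complement, and using $\nu_r(\mathbb R)\le\int_{\mathbb R}z'$, gives
$$\Big|\nu_r((-\infty,x])-\int_{-\infty}^xz'\Big|\le H+2.$$
By (9) and (10), it follows that $|D+K*D|\le H+2+n_c$. Now use $\|K\|_1\le1-c$ and Lemma 3. ∎

By continuity, for all parameters and all $N$,
$$\mathcal E\ge ck^2-C\quad\text{on }\mathcal H_k.\tag{11}$$

## 5. Quantisation of the energy

For integers $k,m,t$, put
$$e_{k,m,t}(\gamma,\varepsilon)=\frac{(\varepsilon+m)^2}{2g}+\frac{gk^2}2+t-\frac1{12}.$$

**Proposition 5.** Uniformly in $\gamma\in[\gamma_0,\pi/2]$ and $\varepsilon\in\mathbb R$, every energy $\mathcal E\le E$ on $\mathcal H_k$ equals $e_{k,m,t}+o(1)$ for some integers $m,t$ with $|k|+|\varepsilon+m|\le C\sqrt E$.

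*Proof.* At fixed $N$ the spectrum is continuous in the parameters. So it suffices to consider a sequence of generic parameters, with $\gamma$ convergent. We multiply the Bethe equations over all roots to the right of a suitable cut.

**Step 1: the cut.** Let $L=\log\log N$. By Lemma 4, there is a point of $[L,2L]$ whose distance from the real parts of all non-real roots tends to infinity. At bounded distance from this point, $P\ne0$, and $T\neq0$ by Lemma 2. There we also have
$$z'=Ns-K'*D+o(1)=Ns+O(1),\qquad Ns\ge\sqrt N .$$
So the nearby real roots are simple, and they are exactly the points where $z\in\mathbb Z+\frac12$. Move the point by $o(1)$ to a point $x_0$ with $z(x_0)\in\mathbb Z$.

Put $\tilde D(y)=D(x_0+y)-D(x_0)$ and $\langle t\rangle=t-\lfloor t+\frac12\rfloor$. Locally uniformly in $y$,
$$\tilde D(y)+K*\tilde D(y)=K*\tilde D(0)-\langle z(x_0+y)\rangle+o(1).$$
The sawtooth term tends to $0$ weak-$*$ in $L^\infty$. To see this, insert the factor $z'/(Ns)=1+o(1)$ and integrate by parts.

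Any weak-$*$ limit $D_\infty$ of $\tilde D$ therefore satisfies $D_\infty+K*D_\infty=K*D_\infty(0)$. Since $\|K\|_1<1$, it is constant, and the equation then makes it zero. Thus $\tilde D\to0$ weak-$*$.

Let $C_\pm=\{\pm(\operatorname{Re}\lambda-x_0)>0\}$, and put
$$\delta=\nu-\nu_0,\qquad\delta_\pm=\delta(C_\pm),\qquad n_+=\nu(C_+),\qquad m_0=\nu_0(C_+).$$
Then $|\delta_\pm|\le C\sqrt E$ and $\delta_++\delta_-=-k$.

For $\alpha\in\{\gamma/2,\gamma\}$, let $\vartheta_\alpha$ be the odd, $i\pi$-periodic function, holomorphic off the imaginary axis, with
$$e^{i\vartheta_\alpha(\lambda)}=\frac{\sinh(\lambda+i\alpha)}{\sinh(\lambda-i\alpha)},\qquad\vartheta_\alpha(+\infty)=2\alpha .$$
For $|\operatorname{Im}\lambda|<\alpha$,
$$\vartheta_\alpha(\lambda)=\pi\operatorname{sgn}\operatorname{Re}\lambda-2\pi\int_0^\lambda K_\alpha.\tag{12}$$
Put $\Psi(\lambda)=\int\vartheta_\gamma(\lambda-\mu)\,\delta(d\mu)$. We claim that
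$$\Psi(x_0)=2\gamma(\delta_--\delta_+)+o(1),\qquad\iint_{C_+\times C_-}\vartheta_\gamma(\lambda-\mu)\,\delta(d\lambda)\delta(d\mu)=2\gamma\delta_+\delta_-+o(1).\tag{13}$$
Indeed, $\vartheta_\gamma-2\gamma$ extends smoothly to $[0,\infty)$ and decays exponentially, together with its derivatives. In the error terms, integrate by parts in each real variable and use $\tilde D(0)=0$ and $\tilde D\to0$ weak-$*$. The error terms involving non-real roots tend to zero because those roots are far from the cut.

**Step 2: an exact identity.** For a root $\lambda_l\in C_+$, we have $Q(\lambda_l\pm i\gamma)\ne0$. Otherwise (3) would produce an infinite progression of roots with step $i\gamma$, and $\gamma/\pi$ is irrational. So (3) gives
$$2\theta+N\vartheta_{\gamma/2}(\lambda_l)\equiv\frac1i\log\prod_{l'\ne l}\frac{\sinh(\lambda_l-\lambda_{l'}+i\gamma)}{\sinh(\lambda_l-\lambda_{l'}-i\gamma)}\pmod{2\pi}.$$
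Sum over the roots in $C_+$. Pairs within $C_+$ cancel, which leaves
$$\Sigma:=2\theta n_++N\int_{C_+}\vartheta_{\gamma/2}\,d\nu-\iint_{C_+\times C_-}\vartheta_\gamma(\lambda-\mu)\,\nu(d\lambda)\nu(d\mu)\in2\pi\mathbb Z.\tag{14}$$

**Step 3: expansion about $\nu_0$.** For $\operatorname{Re}\lambda>0$, put
$$\Omega(\lambda)=2\pi N\int_\lambda^\infty s=2N\arctan e^{-\beta\lambda},\qquad J(\lambda)=N\vartheta_{\gamma/2}(\lambda)-\int\vartheta_\gamma(\lambda-x)\,\nu_0(dx).$$
Note that $\Omega(\lambda-i\gamma)=-\Omega(\lambda)$ and $\Omega(x_0)=2\pi m_0$. We have
$$J(\lambda)=\begin{cases}\Omega(\lambda)+\Omega(\operatorname{Re}\lambda),&|\operatorname{Im}\lambda|\le\gamma,\\ 0,&\gamma\le\operatorname{Im}\lambda\le\pi-\gamma.\end{cases}\tag{15}$$
In the first strip, $J(\lambda)-\Omega(\operatorname{Re}\lambda)$ is holomorphic by (12), and its derivative on the real axis is $\Omega'$ by (9). In the second strip, $\vartheta_\gamma$ extends holomorphically across the imaginary axis, and $J'=0$ on $\operatorname{Im}\lambda=\pi/2$ by (9). Since $J(+\infty)=0$, this proves (15).

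Insert $\nu=\nu_0+\delta$ in the two integrals of (14). The quadratic term is given by (13). As $\vartheta_\gamma$ is odd, the term of order zero is $\int_{C_+}J\,d\nu_0=2\pi m_0^2$. The linear term is $\int\chi\,d\delta$, where
$$\chi(\lambda)=\begin{cases}N\vartheta_{\gamma/2}(\lambda)-\int_{C_-}\vartheta_\gamma(\lambda-x)\,\nu_0(dx),&\lambda\in C_+,\\ \int_{C_+}\vartheta_\gamma(\lambda-x)\,\nu_0(dx),&\lambda\in C_-.\end{cases}$$
The function $\chi$ is bounded and holomorphic on each half-cylinder. It jumps by $J$ across the cut, and it tends to $\pm2\gamma m_0$ at $\pm\infty$. By the Plemelj formula and Liouville's theorem,
$$\chi(\lambda)=\frac1{2\pi i}\int_{x_0-i\gamma}^{x_0+i\gamma}J(\mu)\coth(\lambda-\mu)\,d\mu=m_0\vartheta_\gamma(\lambda-x_0)+\frac1{2\pi i}\int_{x_0-i\gamma}^{x_0+i\gamma}\Omega(\mu)\coth(\lambda-\mu)\,d\mu .$$

Put $R(\mu)=\int\coth(\mu-\lambda)\,\delta(d\lambda)$ and $\mu=x_0+iy$. Conjugation symmetry and the antiperiodicity of $\Omega$ give
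$$\int\chi\,d\delta=-m_0\Psi(x_0)+\mathcal I,\qquad\mathcal I=\frac1\pi\operatorname{Re}\int_0^{\gamma/2}\Omega(\mu)\big(R(\mu-i\gamma)-R(\mu)\big)\,dy.\tag{16}$$

**Step 4: evaluation of $\mathcal I$.** For $0<\operatorname{Im}\mu<\gamma/2$,
$$\frac{\kappa'}\kappa(\mu)=\coth(\mu+\tfrac{i\gamma}2)+\int\big(\coth(\mu-i\gamma-x)-\coth(\mu-x)\big)s(x)\,dx .$$
Indeed, the difference of the two sides is bounded. It is real on the lower boundary by (9). It is imaginary on the upper boundary because $|\kappa(x+i\gamma/2)|=|\sinh(x+i\gamma)|$. By reflection and Liouville's theorem, it vanishes.

Let $\mathfrak a$ be the ratio of the second term on the right of (3) to the first. The logarithmic derivative of (3) now reads
$$R(\mu-i\gamma)-R(\mu)=\frac{F'}F(\mu)-\frac{\mathfrak a'}{1+\mathfrak a}(\mu).$$
By Lemma 2, Cauchy's estimate and $x_0\to\infty$, we have $\Omega F'/F=-4\pi\beta A+o(1)$ on the segment. So the first term contributes $-2\pi A+o(1)$ to $\mathcal I$.

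On the segment, $\mathfrak a=e^{i(\Psi-J-2\theta)}$. Also $\mathfrak a(x_0)=e^{2\pi iz(x_0)}=1$. Hence
$$\Psi(x_0)=2\pi(\varepsilon+2m_0+j)\quad\text{for some }j\in\mathbb Z.\tag{17}$$
By (12) and the bound on $D$, we have $\partial_y\Psi(x_0+iy)=O(1)$. Therefore
$$\partial_y\log\mathfrak a(x_0+iy)=\Omega'(x_0+iy)+O(1).$$

Put $\Lambda=-\Omega'(x_0)$, so that $\Lambda\asymp\Omega(x_0)\to\infty$. For $0\le y\le\gamma/2$ and large $N$, the formula for $\Omega$ gives
$$|\mathfrak a|\le e^{-c\Lambda y},\qquad|\mathfrak a'|\le C\Lambda|\mathfrak a|,\qquad|\Omega-\Omega(x_0)|\le C\Lambda y .$$
At $y=t/\Lambda$, locally uniformly in $t$, we have $\mathfrak a\to e^{-t}$ together with its $t$-derivative, and $\Omega-\Omega(x_0)\to-it$. In particular, $1+\mathfrak a$ stays away from $0$.

The constant $\Omega(x_0)$ contributes $-\pi^{-1}\Omega(x_0)\operatorname{Im}\log(1+\mathfrak a(x_0+i\gamma/2))=o(1)$. By dominated convergence, the rest of $\Omega$ contributes
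$$-\frac1\pi\int_0^\infty\frac{t\,dt}{1+e^t}+o(1)=-\frac\pi{12}+o(1).$$
Thus $\mathcal I=-2\pi(A+\frac1{24})+o(1)=-2\pi h+o(1)$.

**Step 5: conclusion.** Put $m=2n_++j+k$. Comparing (13) with (17), and using $m_0=n_+-\delta_+$, gives
$$2g\delta_+=\varepsilon+m-gk+o(1).$$
In particular $|\varepsilon+m|\le C\sqrt E$. Collecting the terms of (14),
$$\frac\Sigma{2\pi}=\varepsilon\delta_+-m_0^2-jm_0-h+(1-g)\delta_+(k+\delta_+)+o(1).$$
Modulo $1$, we have $m_0^2+jm_0\equiv\delta_+^2-(m-k)\delta_+$. So, modulo $1$ and up to $o(1)$,
$$h\equiv\delta_+(\varepsilon+m-gk-g\delta_+)\equiv\frac{(\varepsilon+m-gk)^2}{4g}.$$
By (1), $\mathcal E+\frac1{12}\equiv2h+k(\varepsilon+m)$ modulo $1$. The proposition follows. ∎

## 6. Multiplicities: proof of Theorem C

**Step 1: the free-fermion point.** At $\gamma=\pi/2$, Slater determinants form an eigenbasis of $\mathcal H_k$. They are indexed by the $n$-subsets $I$ of
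$$\mathcal P=\{p\in\mathbb R/2\pi\mathbb Z:\ e^{iNp}=(-1)^{n-1}e^{-2i\theta}\}.$$
The classical eigenvalue formulas are
$$|v|=2^{-N/2}\prod_{p\in I}|2\cos\tfrac p2|\prod_{p\in\mathcal P\setminus I}|2\sin\tfrac p2|,\qquad u=\pm e^{i\theta+i\sum_Ip}.$$
They are (3) at $\lambda=0$ and $\lambda=i\pi/4$, with $\tan(p_l/2)=-\tanh\lambda_l$.

We expand them as in [1]. The function $f(p)=\log\max(|2\cos\frac p2|,|2\sin\frac p2|)$ is smooth, except that $f'$ jumps by $1$ at $\pm\pi/2$. The substitution $\tan(p/2)=\tanh x$ shows that its mean is $\log\kappa(0)+\frac12\log2$.

Let $2\pi\alpha_\pm/N$ be the distance from $\pm\pi/2$ to the nearest midpoint of two consecutive points of $\mathcal P$. The Euler–Maclaurin formula gives
$$\sum_{\mathcal P}f-\frac N2\log2=N\log\kappa(0)-\frac{2\pi}N\Big(\frac{\alpha_+^2+\alpha_-^2}2-\frac1{12}\Big)+O(N^{-2}).$$

Start from the set $\{|p|<\pi/2\}$. Changing the occupation of a momentum at distance $d$ from $\{\pm\pi/2\}$ lowers $\log|v|$ by $\big|\log|\tan\frac p2|\big|$. This is at least $d$, and it equals $d+O(d^3)$ for small $d$. So at bounded energy, only momenta within $O(1/N)$ of $\pm\pi/2$ change.

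Such a set $I$ arises uniquely as follows. Fill an interval $(-\frac\pi2-\frac{2\pi d_-}N,\frac\pi2+\frac{2\pi d_+}N)$ whose ends are midpoints. Then push particles outwards at its left and right ends according to partitions $\mu$ and $\bar\mu$. The midpoint condition and $|I|=n$ say that $d_\mp=\pm(\varepsilon+m)-k/2$ with $m\in\mathbb Z$. Summing the costs and the momenta gives
$$\mathcal E=\frac{d_-^2+d_+^2}2+|\mu|+|\bar\mu|-\frac1{12}+o(1),\qquad u=\pm e^{-2\pi i(|\mu|-|\bar\mu|-k(\varepsilon+m))/N}.$$
By Lemma 2, $h-\bar h$ is bounded, so $u^2$ determines it. This proves Theorem C at $\gamma=\pi/2$.

**Step 2: compactness.** For $\sigma\in\mathbb Z$, let $\mathcal H_{k,\sigma}\subset\mathcal H_k$ be the sector on which $U^2=e^{4\pi i(k\varepsilon-\sigma)/N}$. Its spectral projection is a fixed polynomial in $e^{-4\pi ik\varepsilon/N}U^2$. So the projection is entire in $\varepsilon$ and independent of $\gamma$.

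Suppose that the energy and $\varepsilon$ are bounded. By (1), (11) and Lemma 2, only finitely many sectors occur, and for large $N$ we have $h-\bar h=\sigma-k\varepsilon$ in $\mathcal H_{k,\sigma}$. It remains to find the energies in each sector.

List the energies in increasing order, $\mathcal E_1\le\mathcal E_2\le\cdots$, either in a sector or in the whole space. The functions $e^{-\mathcal E_i}$ are uniformly bounded and continuous in $(\gamma,\varepsilon)$. Near any parameter point, Proposition 5 confines the energies below $E$ to a small neighbourhood of a fixed finite set. By the intermediate value theorem, these functions are therefore asymptotically equicontinuous.

So every sequence of widths has a subsequence along which all these functions converge locally uniformly. The limits $\mathcal E_i^\infty\in(-\infty,\infty]$ are continuous. Each value $\mathcal E^\infty_i<E$ equals some $e_{k,m,t}$ with $|k|+|\varepsilon+m|\le C\sqrt E$.

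**Step 3: finitely many levels.** Take $\varepsilon=0$. For these labels, $|\partial_\gamma e_{k,m,t}|\le CE$. Hence $\min(\mathcal E_i^\infty,2E)$ is a continuous selection from finitely many $CE$-Lipschitz functions of $\gamma$, and is itself $CE$-Lipschitz.

A level below $E$ thus stays below $2E$ over a $\gamma$-interval whose length does not depend on $E$. Iterating a bounded number of times, it is below $CE$ at $\gamma=\pi/2$. By Step 1, this holds for only finitely many $i$.

The subsequence was arbitrary. So, for fixed $\gamma$ and $\varepsilon=0$, the number of energies below $E$ is bounded in $N$.

**Step 4: bounded traces.** Fix $\gamma$; constants may now depend on it. For even $N,M$ and $\theta=0$, put
$$\mathcal Z(N,M)=\kappa(0)^{-NM}\operatorname{Tr}V^M=\sum_ie^{-2\pi\mathcal E_iM/N}.$$
This is a normalised torus partition function, so $\mathcal Z(N,M)=\mathcal Z(M,N)$.

For $N\ge4$, choose an even $N'\in[N/2,2N/3]$. By Step 3 and $\mathcal E\ge-C$,
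$$\mathcal Z(N,N)\le C_E+e^{-2\pi E/3}\mathcal Z(N,N'),\qquad\mathcal Z(N,N')=\mathcal Z(N',N)\le C\mathcal Z(N',N').$$
Choose $E$ with $Ce^{-2\pi E/3}\le\frac12$. By induction, $\mathcal Z(N,N)$ is bounded. Using symmetry and $\mathcal E\ge-C$ again,
$$\mathcal Z(N,M)\le C^{M/N+N/M}.\tag{18}$$
A real twist only inserts phases, so it cannot increase the trace. Hence $\mathcal E_i^\infty\to\infty$ as $i\to\infty$, for every real $\varepsilon$.

**Step 5: complex twists.** Put $\mathbf W_N(\theta)=\kappa(0)^{-N^2}V^N$. The trace of $\mathbf W_N^r$ is the normalised partition function of the $N\times rN$ torus, with the extra weight $e^{2ij\theta}$ for winding $(j,k)$.

Read in the other direction, $j$ labels the space $\mathcal H_j$ at width $rN$. By (11) and (18), the coefficient of $e^{2ij\theta}$ is at most
$$Ce^{-cj^2/r}\mathcal Z(rN,N')\le C^re^{-cj^2/r}.$$
Thus $|\operatorname{Tr}\mathbf W_N^r|\le C^r$ for $|\operatorname{Im}\theta|\le1$.

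It follows that
$$\Phi_N(\zeta,\theta)=\det(1-\zeta\mathbf W_N)=\exp\Big(-\sum_{r\ge1}\frac{\zeta^r}r\operatorname{Tr}\mathbf W_N^r\Big)$$
is bounded on this strip for $|\zeta|\le c$. So its $r$-th coefficient in $\zeta$ is at most $C^r$ in modulus there.

For real $\theta$, the operator $\mathbf W_N$ is positive semidefinite with bounded trace. So that coefficient is then at most $C^r/r!$. By the three-lines theorem, it is at most $C^r/\sqrt{r!}$ for $|\operatorname{Im}\theta|\le\frac12$. Hence the $\Phi_N$ form a normal family on $\mathbb C\times\{|\operatorname{Im}\theta|<\frac12\}$, with $\Phi_N(0,\theta)=1$.

**Step 6: the multiplicities are constant.** Fix a subsequence from Step 2 and a sector $(k,\sigma)$. Call $(\gamma,\varepsilon)$ *separating* if the numbers $e_{k,m,t}$, for $(m,t)\in\mathbb Z^2$, are distinct there. For each $\gamma$, all but countably many $\varepsilon$ are separating.

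At a separating point, let $d_{m,t}$ be the number of $i$ with $\mathcal E_i^\infty=e_{k,m,t}$. By continuity and local finiteness, $d_{m,t}$ has the same value at all nearby separating points.

Now fix $\gamma$, a label $(m,t)$ and an *arbitrary* real $\varepsilon_0$. Pass to a further subsequence with $\Phi_N\to\Phi$. Choose $R>\exp(2\pi e_{k,m,t}(\gamma,\varepsilon_0))$ such that $\Phi(\cdot,\pi\varepsilon_0)$ has no zero of modulus $R$. For large $N$ and $\varepsilon$ in a fixed complex disc about $\varepsilon_0$, no eigenvalue of $\mathbf W_N$ has modulus $1/R$.

Form the monic polynomial whose roots are the eigenvalues of $\mathbf W_N$ on $\mathcal H_{k,\sigma}$ of modulus greater than $1/R$. Its degree is constant on the disc and bounded in $N$. Its coefficients are bounded and holomorphic in $\varepsilon$. So it has a subsequential limit with holomorphic coefficients.

For real $\varepsilon$, the roots of this limit are numbers $\exp(-2\pi e_{k,m',t'})$, with labels from a finite set. Some multiset of labels occurs for uncountably many $\varepsilon$. By analyticity, it describes the roots throughout the disc.

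Hence $d_{m,t}$ has the same value at all separating points near $\varepsilon_0$. Since $\varepsilon_0$ was arbitrary, $d_{m,t}$ depends only on $\gamma$. It is locally constant in $\gamma$, so it equals its value at $\pi/2$. By Step 1, this value is the number of pairs of partitions with
$$|\mu|+|\bar\mu|=t,\qquad|\mu|-|\bar\mu|=\sigma+km.$$
Every subsequential limit is therefore the multiset in Theorem C. This holds first at separating points, and then everywhere by continuity. ∎

## 7. Proofs of Theorems A, B and D

**Proof of Theorem A.** We have
$$\operatorname{Tr}_{\mathcal H_k}(V^MU^{-S})=\sum_jZ_{j,k}e^{2\pi ij\varepsilon}.$$
Indeed, for $S\le0$, the $|S|$ rows of $U$ implement the shift in $\omega_2$. Their horizontal values sum to $-2kS$, while those of the other rows sum to $2(jN+kS)$. So the flux through the twisted column is $2j$. The case $S>0$ follows from $U^N=e^{2ik\theta}$.

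Since $S+M$ is even, a joint eigenvector contributes
$$\kappa(0)^{NM}\exp\big(-2\pi\mathcal EM/N+2\pi i(h-\bar h)S/N\big).$$
Apply (18) with an even $M'\in[M/2,2M/3]$. It shows that all energies above $E$ together contribute at most $C_\tau e^{-c\tau_2E}$ to the normalised trace. By Theorem C,
$$\kappa(0)^{-NM}\sum_jZ_{j,k}e^{2\pi ij\varepsilon}\longrightarrow|\eta(\tau)|^{-2}\sum_{y\in\varepsilon+\mathbb Z}e^{-\pi\tau_2(y^2/g+gk^2)-2\pi i\tau_1ky},$$
boundedly in $\varepsilon$. The same holds after summing over $k$.

Multiply by $e^{-2\pi ij\varepsilon}$ and integrate over $\varepsilon\in[0,1]$. The right side becomes a Gaussian integral over $y\in\mathbb R$, equal to $\sqrt{g/\tau_2}\,|\eta(\tau)|^{-2}G_{j,k}$.

At $\varepsilon=0$, Poisson summation shows that the total mass converges to the sum of these limits. All terms are nonnegative, so the convergence holds in $\ell^1$. ∎

**Proof of Theorem B.** Let $\ell(\omega)$ be the number of loops separating the primal and dual clusters of a configuration $\omega$. Euler's formula, applied to the thickened clusters, shows that the weight of $\omega$ is proportional to $\sqrt q^{\,\ell(\omega)}q^{\mathbf 1\{\Gamma=\mathbb Z^2\}}$.

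Let $Z_\Gamma$ be the sum of $\sqrt q^{\,\ell}$ over the configurations with group $\Gamma$. Duality, followed by a unit translation, gives $Z_0=Z_{\mathbb Z^2}$.

Rescale the weights so that $a=b=1$. We use the Baxter–Kelland–Wu correspondence [21]: orienting the loops and weighting each left or right turn by $e^{\pm i\gamma/4}$ produces the six-vertex weights. The two orientations of a contractible loop have total weight $2\cos\gamma=\sqrt q$. Each orientation of a non-contractible loop has weight $1$.

If $\Gamma$ is $0$ or $\mathbb Z^2$, all loops are contractible. If $\Gamma=\mathbb Z(j,k)$, there are $2r>0$ non-contractible loops, of class $\pm(j,k)$. When their signs sum to $2d$, the winding is $d(j,k)$. Summing $\cos2\alpha d$ over the orientations gives $(2\cos\alpha)^{2r}$. Taking $\alpha=\pi/2$ and $\alpha=\gamma$, we obtain, as in [4–6],
$$2Z_0=\sum_{j,k}(-1)^{\gcd(j,k)}Z_{j,k},\qquad Z_{\mathbb Z(j,k)}=\sum_d\big(\cos2\gamma d-(-1)^d\big)Z_{dj,dk}.$$

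Now apply the $\ell^1$ convergence of Theorem A. The limiting weights are nonnegative. Their sum is positive, because $W_{\mathbb Z(j,k)}\sim qG_{j,k}$ for long primitive vectors $(j,k)$. ∎

**Proof of Theorem D.** At $\theta=0$, the operator $\mathbf H$ is unitarily equivalent to $2i\sin\gamma\,(\mathbf T^{-1}\mathbf T')(i\gamma/2)-N\cos\gamma$ [16]. Put $e_\infty=2i\sin\gamma\,(\kappa'/\kappa)(i\gamma/2)-\cos\gamma$. The rescaled eigenvalues are then
$$\mathcal E'=\frac{iN}{2\pi\beta}\,\frac{F'}F(i\gamma/2).$$
If $\mathcal E\le E$, Lemma 2 gives $\mathcal E'=A+B+o(1)=\mathcal E+o(1)$.

Conversely, differentiate (5) and let $\lambda\to i\gamma/2$ along the imaginary axis. This is justified because $Y$ vanishes to order $N$ at $0$. We get
$$\frac{2\pi\mathcal E'}N=\sum_\rho\operatorname{Re}\frac1{\cosh\beta\rho}-\int s(x)\coth^2(\beta x)\log(1+Y(x))\,dx .$$
Here $\operatorname{Re}(1/\cosh\beta\rho)\ge w(\rho)$. Also $\int s\coth^2(\beta x)|Y|\le C/N$ by Lemma 1.

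So $\mathcal E'\le E$ implies (6), and hence $\mathcal E\le CE$ for large $N$. The two low-lying spectra therefore have the same limit. Since $g<1$, its lowest level is simple and the next lies $g/2$ above it. This gives the stated gap. ∎
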